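\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Bun}{\operatorname{Bun}}
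\newcommand{\Vect}{\operatorname{Vect}}
\newcommand{\Pure}{\operatorname{Pure}}
\newcommand{\lmod}{\textup{-mod}}
\newcommand{\perf}{\textup{-perf}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{defnthm}[equation]{Definition-Theorem}
\newtheorem{eg}[equation]{Example}
\newtheorem{rmk}[equation]{Remark}

\begin{document}

\title[Sheaves on adjoint quotients and their elliptic analogues]{Derived categories of sheaves on adjoint quotients\\ and their elliptic analogues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group. We determine the dg category of all constructible sheaves, and of all coherent $D$-modules, on $\fg/G$, on $G/G$, and on the stack of degree zero semistable $G$-bundles on an elliptic curve. Each block consists of modules over a graded Hecke algebra in which Lusztig's equivariant parameter is replaced by the cycle classes of root hypersurfaces. These classes act by zero on character sheaves on $G$, which accounts for the smash products found there by P.~Li. On an elliptic curve they do not, and we show that the smash product description fails already for $SL_3$.
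\end{abstract}

\maketitle

\section{Introduction}

\subsection{Springer correspondence and character sheaves}
Let $G$ be a connected complex reductive group with maximal torus $T$, Weyl group $W$ and nilpotent cone $\cN_G\subset\fg$. Write $\Sym_V$ for the graded symmetric algebra on $V$, and $\#$ for the smash product. Lusztig's generalized Springer correspondence \cite{L1} describes perverse sheaves on $\cN_G/G$ by representations of relative Weyl groups $W^M$. Rider and Russell \cite{RR1,RR2} showed that the blocks of the derived category are governed by the algebras $\CC[W^M]\#\Sym_{\fz^*[-2]}$, where $\fz$ is the centre of the Levi subalgebra $\fm$. Li \cite{Li1} lifted this to dg categories and glued over the faces of the alcove. For $G$ simple and simply-connected he obtained a decomposition of the dg category of character sheaves,
\begin{equation}\label{li}
\operatorname{Ch}(G)\simeq\bigoplus_{I}\big(\CC[\widetilde W^I]\#\Sym_{\fz_I[1]}\lmod\big)^{\oplus c_I},
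\end{equation}
where the $\widetilde W^I$ are relative affine Weyl groups. He treated reductive groups in \cite{Li2}.

The motivation in \cite{Li1} is geometric Langlands in genus one, since $G/G$ classifies degree zero semistable bundles on a nodal cubic. It is one of three such stacks. For $C=\Ga$, $\Gm$ or an elliptic curve $E$, put
$$G_{\Ga}=\fg/G,\qquad G_{\Gm}=G/G,\qquad G_E=\Bun_G^{0,ss}(E),$$
where degree zero means topologically trivial. Two questions arise. What replaces \eqref{li} for a smooth curve? And what happens when all sheaves are allowed, with no condition on the singular support?

There are partial answers. For $\fg/G$, Gunningham described the abelian category of $D$-modules \cite{G1} and decomposed the derived category into blocks \cite{G2}. Each block is governed by a monad which is filtered by a relative Weyl group, and he found that this filtration need not split. For $G_E$, Ben-Zvi and Nadler \cite{BZN1} constructed the Springer correspondence, and the local geometry is studied in \cite{LN,FGL}. In this paper we answer both questions, for all three stacks and all blocks.

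\subsection{Hecke algebras and the main theorem}\label{data}
Put $T_C=X_*(T)\otimes C$. Each root defines a homomorphism $T_C\to C$. A \emph{layer} is a connected component $Z$ of an intersection of kernels of roots; $T_C$ itself is a layer. Let $M_Z\supset T$ be the connected reductive subgroup whose roots are those trivial on $Z$. A \emph{cuspidal datum} is a pair $\bc=(Z,\cC)$, where $Z$ is a layer and $\cC$ is an irreducible cuspidal perverse sheaf on $\cN_M/M$, for $M=M_Z$. There are finitely many of them. We attach to $\bc$ the following.
\begin{itemize}
\item The centre $\fz$ of $\fm$, which is the tangent space of $Z$, and a parabolic subgroup $P$ with Levi factor $L=C_G(\fz)$. The weights of $\fz$ on its nilradical are called positive.
\item The finite group $\Gamma=\operatorname{Stab}_W(Z,\cC)/W_M$, which acts on $Z$. A choice of isomorphisms $\gamma_*\cC\simeq\cC$ gives a $2$-cocycle $\natural$ on $\Gamma$.
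\item The \emph{walls}, that is, the layers $H\subset Z$ of codimension one. For a wall $H$, the group $M$ is a maximal Levi subgroup of $M_H$. Let $s_H\in\Gamma$ be the nontrivial element of $N_{M_H}(M)/M$. Let $\fn_H$ be the nilradical of $\operatorname{Lie}(P\cap M_H)$, and $\alpha_H$ the indivisible weight of $\fz$ on it. Put $\langle u,\alpha_H^\vee\rangle=(u-s_Hu)/\alpha_H$ for $u\in\fz^*$.
\item Lusztig's parameter $c_H$. It is the least integer $c\ge2$ with $\operatorname{ad}(e)^{c-1}\fn_H=0$, for $e$ generic in the support of $\cC$.
\end{itemize}

We work in either of two sheaf theories. The dg category $\Sh_c(Y)$ consists of bounded constructible complexes, or of bounded coherent complexes of $D$-modules, and $\Sh(Y)$ is its ind-completion. The category of kernels $\Sh(Z\times Z)$ is monoidal under convolution $*$, and acts on $\Sh(Z)$. Let $\delta_\gamma$ be the kernel of $\gamma_*$. Since $s_H$ fixes $H$ pointwise, the cycle class of $H$ is a morphism $[H]:\delta_1\to\delta_{s_H}[2]$; see \eqref{homs}. Consider the kernel
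$$\HH_\bc=\bigoplus_{\gamma\in\Gamma}\Sym_{\fz^*[-2]}\otimes\delta_\gamma,$$
with the evident morphisms $T_\gamma:\delta_\gamma\to\HH_\bc$ and $u:\delta_1\to\HH_\bc[2]$, $u\in\fz^*$. Let $T_H$ be the multiple of $T_{s_H}$ singled out by Lusztig (Theorem~\ref{lusztig}(4)), and put $\Delta_H=T_H\circ[H]$.

\begin{defnthm}\label{hecke}
In the homotopy category of kernels, $\HH_\bc$ has a unique algebra structure for which the products $u_1\cdots u_nT_\gamma$ are the inclusions of the corresponding summands and
\begin{equation}\label{relations}
T_\gamma T_\eta=\natural(\gamma,\eta)T_{\gamma\eta},\qquad uv=vu,\qquad
T_\gamma\,u\,T_\gamma^{-1}=\gamma u-\sum_{H:\ \gamma^{-1}\alpha_H<0}c_H\langle\gamma u,\alpha_H^\vee\rangle\,\Delta_H .
\end{equation}
It has a distinguished lift to an algebra in the dg category $\Sh(Z\times Z)$, the \emph{formal lift} (Definition~\ref{formallift}), which is determined by the data in \eqref{relations}. We call it the \emph{Hecke algebra} of $\bc$.
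\end{defnthm}

Informally, the formal lift is the one with no higher products. Write $\HH_\bc\lmod$ for the dg category of $\HH_\bc$-modules in $\Sh(Z)$, and $\HH_\bc\perf$ for its compact objects.

\begin{thm}\label{main}
For every connected reductive $G$, for $C=\Ga,\Gm,E$, and in both sheaf theories, there are equivalences of dg categories
$$\Sh_c(G_C)\simeq\bigoplus_{\bc}\HH_\bc\perf,\qquad\qquad\Sh(G_C)\simeq\bigoplus_{\bc}\HH_\bc\lmod,$$
where $\bc$ runs over the $W$-orbits of cuspidal data. The free module $\HH_\bc*\cF$ corresponds to the parabolic induction $I_\bc(\cF)$ of $\cF\boxtimes\cC$.
\end{thm}

\begin{rmk}
The relations \eqref{relations} are those of Lusztig's graded Hecke algebra \cite{L2}, with his equivariant parameter $\br\in H^2(B\Gm)$ replaced by $[H]$. No $\Gm$-equivariance is imposed in Theorem~\ref{main}. The class $[H]$ acts by zero on skyscraper sheaves, which is why only smash products are seen on the nilpotent cone.
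\end{rmk}

Here is the plan of the proof. Near each semisimple point, $G_C$ is the adjoint quotient of a reductive Lie algebra. The Springer correspondence then gives the blocks, and a basis for the monad of each block. The commutator of $T_\gamma$ and $u$ has degree two, so it can be found at the generic points of the walls. There $\Gm$ acts by dilation, and we read off the answer from Lusztig's relation. Finally a weight argument excludes higher products.

\subsection{Elliptic character sheaves}
Following Lusztig's definition of admissible complexes, we call \emph{character sheaves} on $G_C$ the simple summands of the objects $I_\bc(\cL)$, for $\cL$ a rank one local system on $Z$. Put $A_{\bc,\cL}=\Hom^*(I_\bc\cL,I_\bc\cL)^{op}$, and let $\Gamma_\cL\subset\Gamma$ be the stabilizer of $\cL$.

\begin{cor}\label{characters}
\begin{enumerate}
\item The objects $I_\bc(\cL)$ for nonconjugate pairs $(\bc,\cL)$ are orthogonal, and
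$$A_{\bc,\cL}=\bigoplus_{\gamma\in\Gamma_\cL}H^*(Z)\otimes\Sym_{\fz^*[-2]}\cdot T_\gamma .$$
The last relation of \eqref{relations} holds in $A_{\bc,\cL}$, where $\Delta_H=0$ if $s_H\notin\Gamma_\cL$. Otherwise $\Delta_H$ is the class of $H$ in $H^2(Z)$ times $T_H$, formed with the isomorphism $s_{H*}\cL\simeq\cL$ which is the identity on $H$.
\item For $C=\Gm$, every $\Delta_H$ is zero in $A_{\bc,\cL}$.
\item For $C=E$ and $\cL$ of finite order, the thick subcategory generated by $I_\bc(\cL)$ is $A_{\bc,\cL}\perf$.
\end{enumerate}
\end{cor}

Part (2) agrees with the Ext groups found in \cite{Li1}. For $C=E$, $Z=T_E$ and $\cL$ trivial, we get the algebra $A$ generated by $\CC[W]\#H^*(T_E)$ and $\Sym_{\ft^*[-2]}$, in which $\ft^*$ commutes with $H^*(T_E)$ and
\begin{equation}\label{principal}
s_\alpha\cdot u-s_\alpha(u)\cdot s_\alpha=2\langle u,\alpha^\vee\rangle\,[\ker\alpha]\qquad(\alpha\text{ simple}).
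\end{equation}
For $GL_n$ this is an affine wreath product algebra. Maksimau and Minets \cite{MM} obtained it as a convolution algebra for torsion sheaves on a curve, and theirs is the closest earlier result to \eqref{relations}.

\begin{cor}\label{notsmash}
For $G=SL_3$, the graded algebra $A$ is not isomorphic to $\CC[W]\#(H^*(T_E)\otimes\Sym_{\ft^*[-2]})$. Hence there is no equivalence, preserving simple objects, between the block generated by the elliptic Springer sheaf and the finite dimensional modules over $\CC[W\ltimes\pi_1(T_E)]\#\Sym_{\ft[1]}$ on which $\pi_1(T_E)$ acts unipotently.
\end{cor}

\begin{eg}
\begin{itemize}
\item $G=GL_n$. There is a single block, with $Z=C^n$ and $\Gamma=\mathfrak S_n$.
\item $G=SL_2$. The layers are $C$ and the points of $C[2]$, and each carries one cuspidal datum. So $\Sh(G_C)=\HH\lmod\oplus\Vect^{\oplus m}$, with $m=1,2,4$ for $C=\Ga,\Gm,E$.
\item $G=Sp_4$, with roots $\pm2x,\pm2y,\pm x\pm y$. For $a\in C[2]$, the layer $Z=\{x=a\}$ carries a cuspidal datum with $\Gamma=\{\pm1\}$. Its walls are the points $y\in C[2]$. We have $(\alpha_H,c_H)=(y,3)$ at $y=a$, and $(2y,2)$ at the others. So one reflection can have different parameters on different walls.
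\end{itemize}
\end{eg}

\subsection{Relation to geometric Langlands in genus one}
The stack $G_E$ is open in $\Bun_G(E)$, so Theorem~\ref{main} describes the degree zero semistable part of the automorphic category. In \cite{Li1}, formula \eqref{li} is rewritten in terms of quasi-coherent sheaves on derived tori modulo finite groups, and is proposed as the semistable part of the Betti correspondence \cite{BZN2} for the nodal curve. Corollary~\ref{notsmash} shows that the analogous description is false for smooth curves. We do not treat unstable bundles or other degrees. For the related cocenter of the affine Hecke category, see \cite{LNY}.

\section{Preliminaries on dg categories and kernels}

\subsection{Conventions}
Our stacks are of finite type over $\CC$, with affine stabilizers. We use the dg enhancement of the sheaf operations and the resulting calculus of kernels; see \cite{DG,HM}. The symbol $\otimes$ between sheaves is the $!$-tensor product. A complex which is only bounded below is viewed in $\Sh(Y)$ as the colimit of its truncations. Base change and the projection formula for $(f^!,f_*)$ hold for such complexes.

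Convolution is $A*B=p_{13*}(p_{12}^!A\otimes p_{23}^!B)$. All the kernels that we construct have constructible, respectively regular holonomic, cohomology. Statements about them can therefore be checked in the analytic topology. We have $\delta_\gamma=(\gamma,1)_*\omega_Z$, so base change gives
\begin{equation}\label{homs}
\Hom^j(\delta_\gamma,\delta_\eta)=H^j_{Z^{\gamma^{-1}\eta}}(Z)=\bigoplus_{Y}H^{j-2\operatorname{codim}Y}(Y),
\end{equation}
where $Y$ runs over the components of the smooth fixed locus $Z^{\gamma^{-1}\eta}$.

\subsection{Monads of induction functors}
Consider a diagram $X\xleftarrow{p}\widetilde X\xrightarrow{q}Z\times N$, where $Z$ is a variety, $p$ is proper and representable, and $q$ is smooth. Let $\cC$ be a constructible complex on $N$. The functor $I(\cF)=p_*q^!(\cF\boxtimes\cC)$ preserves $\Sh_c$, and is convolution with a kernel $\cP$ on $X\times Z$. Let $(Z',I',\cP')$ come from a second such diagram with the same $X$. Write $\CC_z$ for a skyscraper sheaf.

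\begin{prop}\label{monad}
Let $R$ be the right adjoint of $I$. There is a bounded below kernel $\cK$ on $Z\times Z'$, with constructible cohomology, such that:
\begin{enumerate}
\item $\Hom(B,\cK)=\Hom(\cP*B,\cP')$ for $B\in\Sh(Z\times Z')$, and $RI'=\cK*-$;
\item the $!$-stalk of $\cK$ at $(z,z')$ is $\Hom(I\CC_z,I'\CC_{z'})$;
\item if the two diagrams coincide, then $\cK$ is an algebra in $\Sh(Z\times Z)$, and the image of $I$ generates a subcategory of $\Sh(X)$ equivalent to $\cK\lmod$.
\end{enumerate}
\end{prop}

\begin{proof}
Up to a shift, $R(\cG)=\mathrm{pr}_{Z*}(\mathrm{pr}_N^!\mathbb D\cC\otimes q_*p^!\cG)$. By base change and the projection formula, this is convolution with a kernel $\cP^\vee$. The same formula holds after taking the product of the diagram with $Z'$. So $\cK=\cP^\vee*\cP'$ satisfies (1). For (2), take $B=\CC_{(z,z')}$.

In case (3), part (1) says that $\cK$ is the internal endomorphism object of $\cP$. Hence it is an algebra, and $\cK*-$ is the monad $RI$. The functor $R$ is continuous because $I$ preserves compact objects, and it is conservative on the subcategory generated by the image of $I$. Now apply the Barr--Beck--Lurie theorem \cite[\S4.7]{Lur}.
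\end{proof}

\section{Local structure of $G_C$}

\subsection{The Lie algebra}
Let $Q\subset G$ be a parabolic subgroup with Levi factor $M$ and nilradical $\fn$, and let $\cC$ be an irreducible cuspidal sheaf on $\cN_M/M$. Pull $\cC$ back to $(\fz+\cN_M+\fn)/Q$ and push it forward to $\fg/G$; call the result $K$. Define $K_0$ in the same way without $\fz$. First Chern classes of characters of $M$ give an action of $\Sym_{\fz^*[-2]}$ on $K$ and $K_0$. We quote the following facts.

\begin{thm}[\cite{L1,L2,L3}; see also \cite{RR1,RR2,So}]\label{lusztig}\leavevmode
\begin{enumerate}
\item Every simple perverse sheaf on $\cN_G/G$ is, up to shift, a summand of some $K_0$. The complexes $K_0$ attached to nonconjugate pairs $(M,\cC)$ are orthogonal.
\item Up to shift, $K$ is the intermediate extension of its restriction to the locus where the $\fz$-component has centralizer $M$. The group $W^M=N_G(M)/M$ fixes $\cC$. Its action on this locus therefore gives automorphisms $T_w$ of $K$, defined up to scalars, which restrict to $K_0$.
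\item $\Hom^*(K_0,K_0)$ is a free $\Sym_{\fz^*[-2]}$-module with basis $(T_w)_{w\in W^M}$.
\item If $M$ is a maximal Levi subgroup, then $W^M=\{1,s\}$. Let $\Gm$ act on $\fg$ with weight $-2$, let $\br$ be the generator of $H^2(B\Gm)$, and define $\alpha,c$ as in \S\ref{data}. For a suitable normalization of $T_s$, the $\Gm$-equivariant endomorphisms of $K_0$ satisfy
$$T_s^2=1,\qquad T_s\,u-s(u)\,T_s=c\,\langle u,\alpha^\vee\rangle\,\br .$$
\end{enumerate}
\end{thm}

\subsection{Charts}
Let $Q\supset T$ be a parabolic or Levi subgroup of $G$. We define $Q_C$ as we did $G_C$. For parabolic $Q$, the stack $Q_E$ consists of the bundles whose associated Levi bundle is semistable of degree zero. Every point of $Q_C$ has a degree zero reduction to a Borel subgroup, and so specializes to a point coming from $T_C$. This defines a morphism $\chi:Q_C\to T_C/W_Q$, where $W_Q$ is the Weyl group of $Q$ \cite{BZN1,FGL}.

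View $t\in T_E$ as a homomorphism from $\pi_1(E)$ to the maximal compact subgroup $T_c\subset T$. Then in all three cases $t\in T_C$ has a centralizer $Q^t\subset Q$, with Lie algebra $\fq^t$. Let $G_t$ be the identity component of $G^t$. Its roots are those trivial at $t$, and $G^t/G_t=\operatorname{Stab}_W(t)/W_{G_t}$. For $x\in\fq^t$, let $t\exp(x)\in Q_C$ denote $t+x$, or $te^x$, or the bundle with Dolbeault operator $\bar\partial_t+x\,d\bar\zeta$. Here $d\zeta$ is a nonzero holomorphic form on $E$. Let $\fq^t_\epsilon$ be the set of $x$ whose eigenvalues, in a fixed faithful representation of $G$, have absolute value less than $\epsilon$.

\begin{prop}[{cf. \cite{LN,FGL}}]\label{chart}
For small $\epsilon$, the map $x\mapsto t\exp(x)$ identifies the analytic stack $\fq^t_\epsilon/Q^t$ with the open substack of $Q_C$ lying over the image of $t\exp(\ft_\epsilon)$ in $T_C/W_Q$.
\end{prop}

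\begin{proof}
For $\Ga$ and $\Gm$ this is the usual slice at a semisimple element. Let $C=E$, and let $V$ be a representation of $Q$. Fourier series decompose the Dolbeault complex of the associated bundle into complexes $x+\mu:V'\to V'$. Here $V'$ is an eigenspace of $t$, and $\mu$ runs over a translate of a lattice in $\CC$, which contains $0$ only if $V'=V^t$. For small $\epsilon$, the cohomology is therefore that of $x:V^t\to V^t$.

Taking $V=\fq$ shows that our map is an isomorphism on tangent complexes. Now apply the same computation to homomorphisms between the bundles attached to $x$, $x'$ and a faithful representation. It shows that every isomorphism $t\exp(x)\to t\exp(x')$ is a constant element of $Q^t$. So the map is an open embedding. Its image contains $t\exp(\ft_\epsilon)$, hence every point specializing to this set. It contains nothing else, because $x$ specializes to a conjugate of an element of $\ft_\epsilon$.
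\end{proof}

\subsection{Induction}
Fix a cuspidal datum $\bc=(Z,\cC)$, with the notation of \S\ref{data}. The formula $(z,x)\mapsto z\exp(x)$ defines a morphism $Z\times\cN_M/M\to L_C$. It is algebraic also for $C=E$. Indeed the bundle $z$, trivialized at the origin, reduces canonically to the centre of $M$, and $\exp(x)$ is induced from the nontrivial $\Ga$-torsor along $a\mapsto e^{ax}$. Put
$$G_C\xleftarrow{\ p\ }\widetilde X:=P_C\times_{L_C}(Z\times\cN_M/M)\xrightarrow{\ q\ }Z\times\cN_M/M,\qquad I_\bc(\cF)=p_*q^!(\cF\boxtimes\cC).$$

\begin{lem}\label{local}
Let $z\in Z$. Then $P_z=P\cap G_z$ is a parabolic subgroup of $G_z$ with Levi factor $M$; let $\fn_z$ be its nilradical. Over $z\exp(\fz_\epsilon)\subset Z$, the map $p$ is
$$(\fz_\epsilon+\cN_M+\fn_z)/P_z\longrightarrow\fg^z_\epsilon/G_z\longrightarrow\fg^z_\epsilon/G^z\subset G_C .$$
In particular $p$ is proper and representable, and $q$ is smooth.
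\end{lem}

\begin{proof}
The roots of $L$ are constant on $Z$, so $M$ is the identity component of $L^z$. By Proposition~\ref{chart}, this part of $\widetilde X$ is the fibre product of
$$\mathfrak p^z_\epsilon/P^z\longrightarrow\fm_\epsilon/L^z\longleftarrow(\fz_\epsilon+\cN_M)/M,$$
which is the stack in the statement. The preimage under $p$ of a small chart at $t$ is the disjoint union of these pieces over the finite set $Z\cap Wt$.
\end{proof}

\begin{prop}\label{generate}
The images of the functors $I_\bc$ generate $\Sh(G_C)$.
\end{prop}

\begin{proof}
For a layer $Y$, let $Y^\circ=\{y\in Y:G_y=M_Y\}$. The images of the $Y^\circ$ stratify $T_C/W$. By Proposition~\ref{chart}, the map
$$e_Y:Y^\circ\times\cN_{M_Y}/M_Y\to G_C,\qquad(y,x)\mapsto y\exp(x),$$
is a finite \'etale cover of the reduced preimage of a stratum. So every bounded complex on $G_C$ is obtained by cones and summands from direct images under the $e_Y$.

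There are finitely many nilpotent orbits. On the product of $Y^\circ$ with one of them, an equivariant sheaf or $D$-module is a sum of external products. By Theorem~\ref{lusztig}(1), it thus suffices to treat $e_{Y*}(\cF\boxtimes K_0)$, where $K_0$ comes from a Levi subgroup $M\supset T$ of $M_Y$ and a cuspidal sheaf $\cC$. Let $Z\supset Y$ be the layer with $M_Z=M$, and $i:Y^\circ\to Z$ the inclusion. By Lemma~\ref{local}, the algebraic map $(y,x)\mapsto y\exp(x)$ identifies $Y^\circ\times(\cN_M+\fn_y)/P_y$ with the part of $\widetilde X$ over $Y^\circ$; note that $P_y$ is independent of $y\in Y^\circ$. By base change, $e_{Y*}(\cF\boxtimes K_0)$ is a shift of $I_{(Z,\cC)}(i_*\cF)$.
\end{proof}

\section{Derived Springer theory on $G_C$}

Fix $\bc$, write $I=I_\bc$, and let $\cP$ and $\cK$ be as in Proposition~\ref{monad}. In this section we determine the algebra $\cK$ in the homotopy category.

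\subsection{A basis}
Line bundles pulled back along $\widetilde X\to BM$ give morphisms $u:\cP\to\cP[2]$, for $u\in\fz^*$. They commute with each other.

Over $Z^\circ$ the map $q$ is an isomorphism, and $p$ is $(z,x)\mapsto z\exp(x)$. A representative in $N_G(T)$ of $\gamma\in\Gamma$ acts on $Z^\circ\times\cN_M/M$ over $G_C$. Together with the chosen isomorphism $\gamma_*\cC\simeq\cC$, it gives an isomorphism $\cP*\delta_\gamma\to\cP$ over $G_C\times Z^\circ$.

Up to shift, $\cP$ is the intermediate extension from this open set. Indeed the support of $\cP$ is finite over $G_C$, so this follows from Lemma~\ref{local} and Theorem~\ref{lusztig}(2). Hence the isomorphism extends uniquely to $T_\gamma:\cP*\delta_\gamma\to\cP$, and $T_\gamma T_\eta=\natural(\gamma,\eta)T_{\gamma\eta}$. By Proposition~\ref{monad}(1) we view $u$ and $T_\gamma$ as morphisms to $\cK$.

\begin{prop}\label{pbw}
The products $u_1\cdots u_nT_\gamma$ define an isomorphism $\bigoplus_\gamma\Sym_{\fz^*[-2]}\otimes\delta_\gamma\to\cK$. If $\bc'$ is not conjugate to $\bc$, the images of $I_\bc$ and $I_{\bc'}$ are orthogonal.
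\end{prop}

\begin{proof}
Both claims can be checked on the $!$-stalks of the kernels of Proposition~\ref{monad}. For $z\in Z$, let $K_z$ be the complex $K_0$ attached to $(G_z,P_z,\cC)$. By Lemma~\ref{local}, $I\CC_z$ is up to shift the direct image of $K_z$ along $\cN_{G_z}/G_z\to\cN_{G_z}/G^z$, and the target is a closed substack of $G_C$. Hence
$$\Hom^*(I\CC_z,I'\CC_{z'})=\bigoplus_{w\in W_{G_z}\backslash\{w\in W:\ wz'=z\}}\Hom^*_{\cN_{G_z}/G_z}(K_z,w_*K'_{z'})$$
up to a shift, which is zero if $\bc'=\bc$.

By Theorem~\ref{lusztig}(1), a summand vanishes unless $w(M',\cC')$ is conjugate to $(M,\cC)$ under $G_z$. Both groups contain $T$, so in that case we may choose $w$ in its coset with $w(M',\cC')=(M,\cC)$. Then $wZ'=Z$, because a layer is determined by its group and one of its points. This proves the orthogonality.

For $\bc'=\bc$, the nonzero summands are thus indexed by the orbits of $N_{G_z}(M)/M$ on $\{\gamma\in\Gamma:\gamma z'=z\}$. Near $z$, the isomorphism $T_\gamma$ is the direct image of an isomorphism on $\fg^z_\epsilon/G_z$, since this is so over $Z^\circ$. So it gives an isomorphism $K_z\simeq\gamma_*K_{z'}$ in the summand of $\gamma$. By Theorem~\ref{lusztig}(3), this summand is free over $\Sym_{\fz^*[-2]}$ with basis $T_wT_\gamma$, for $w\in N_{G_z}(M)/M$. On the other hand, the $!$-stalk of $\delta_\gamma$ at $(z,z')$ is $\CC$ if $\gamma z'=z$, and zero otherwise.
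\end{proof}

\subsection{The Hecke relation}

\begin{lem}\label{rankone}
Let $C=\Ga$, let $M$ be a maximal Levi subgroup of $G$, and let $H$ be the unique wall. There is a universal constant $\kappa\ne0$ such that
$$T_H\,(s_Hv)\,T_H=v-\kappa\,c_H\langle v,\alpha_H^\vee\rangle\Delta_H\qquad(v\in\fz^*).$$
\end{lem}

\begin{proof}
All our constructions are equivariant for the dilation action of $\Gm$, and so is the isomorphism of Proposition~\ref{pbw}. By the equivariant form of \eqref{homs},
$$\Hom^2_{\Gm}(\delta_1,\cK)=\CC\br\oplus\fz^*\oplus\CC\Delta_H .$$
Take the $!$-stalk at $(0,0)$. The morphism $[H]$ becomes multiplication by the equivariant Euler class of the normal line of $H$. This is $\br/\kappa$ with $\kappa=\pm\frac12$, the sign depending only on conventions. So $\Delta_H$ becomes $\br T_H/\kappa$. By Theorem~\ref{lusztig}(3), $\Hom^*(K_0,K_0)$ is even, so $\Hom^*_{\Gm}(K_0,K_0)$ is free over $\CC[\br]$. Hence the displayed space maps injectively to $\Hom^2_{\Gm}(K_0,K_0)$. There the formula is Theorem~\ref{lusztig}(4) with $u=s_Hv$. Now forget the equivariance.
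\end{proof}

From now on we divide the Chern classes $u$ by $\kappa$, so that the lemma holds with $\kappa=1$. Let $\Gamma_0\subset\Gamma$ be the subgroup acting trivially on $Z$. By Proposition~\ref{pbw} and \eqref{homs}, $\Hom^2(\delta_1,\cK)=U_0\oplus U_1\oplus U_2$, where
$$U_0=\bigoplus_{\eta\in\Gamma_0}\fz^*\cdot T_\eta,\qquad U_1=\bigoplus_{\eta\in\Gamma_0}H^2(Z)\cdot T_\eta,\qquad U_2=\bigoplus_{\eta\notin\Gamma_0}H^2_{Z^\eta}(Z)\cdot T_\eta .$$
The subspaces $U_1$ and $U_2$ are stable under conjugation by the $T_\gamma$.

\begin{prop}\label{relation}
After adding to each $u\in\fz^*$ an element $b(u)\in U_1$, depending linearly on $u$, the relations \eqref{relations} hold in $\cK$, and Proposition~\ref{pbw} remains true.
\end{prop}

\begin{proof}
Put $d_\gamma(v)=T_\gamma(\gamma^{-1}v)T_\gamma^{-1}-v$, for $v\in\fz^*$. It vanishes over $Z^\circ$, where $T_\gamma$ is induced by an automorphism of $Z^\circ\times\cN_M/M$. So its component in $U_0$ is zero.

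The space $H^2_{Z^\eta}(Z)$ has a basis indexed by the components of $Z^\eta$ of codimension one. The coefficient of such a component can be computed on a small ball around a general point $z$ of it. If the component is not a wall, then $z\in Z^\circ$ and the coefficient is zero. Suppose it is a wall $H$, so that $G_z=M_H$.

Near $z$, the kernel $\cP$ is the direct image of the Lie algebra kernel of $(G_z,P_z,\cC)$. Through $T_\gamma$ it is also identified with the direct image of the kernel of $(G_z,{}^\gamma P\cap G_z,\cC)$. The two kernels are identified by the unique isomorphism which is the identity over $Z^\circ$. The operator $v$ is the Chern class on the first, and $T_\gamma(\gamma^{-1}v)T_\gamma^{-1}$ is the Chern class on the second.

If $\gamma^{-1}\alpha_H>0$, the two parabolic subgroups are equal, and $d_\gamma(v)=0$ near $z$. Otherwise they are opposite, as they are for $\gamma=s_H$. Then $d_\gamma(v)=d_{s_H}(v)$ near $z$, and this is given by Lemma~\ref{rankone}. We conclude that
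$$d_\gamma(v)=e_\gamma(v)-\sum_{H:\ \gamma^{-1}\alpha_H<0}c_H\langle v,\alpha_H^\vee\rangle\Delta_H,\qquad e_\gamma(v)\in U_1 .$$

By its definition $\gamma\mapsto d_\gamma$ is a $1$-cocycle with values in $\Hom(\fz^*,U_1\oplus U_2)$. So $\gamma\mapsto e_\gamma$ is a $1$-cocycle too, and $b=|\Gamma|^{-1}\sum_\gamma e_\gamma$ satisfies $\gamma b-b=-e_\gamma$. Replacing $u$ by $u+b(u)$ removes the term $e_\gamma$, and gives the last relation of \eqref{relations}.

It remains to see that the new generators commute. An element $\eta\in\Gamma_0$ acts trivially on $\fz$, so it is represented in $L$. It then acts on all of $\widetilde X$, preserving our line bundles. So $T_\eta$ commutes with the original $u$, and $e_\eta=0$. It follows that $\eta b=b$, that is, $b(u)$ commutes with $T_\eta$. Thus $b(u)$ commutes with all $v$ and all $b(v)$. Finally, the change of generators is unitriangular for the filtration by degree in $u$, so it preserves Proposition~\ref{pbw}.
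\end{proof}

\section{Proof of the main theorem and its corollaries}

\begin{proof}[Proof of Definition-Theorem~\ref{hecke}]
The algebra structure exists by Proposition~\ref{relation}. To see that it is unique, multiply two monomials $u_1\cdots u_nT_\gamma$ and move the $T_\gamma$ to the right by \eqref{relations}. Each correction term is a product of lower degree in $u$, precomposed with a known morphism between the kernels $\delta_\eta$. By induction on the degree, the relations determine the product. The formal lift is constructed in the appendix.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Conjugate cuspidal data, with conjugate parabolic subgroups, give functors with the same image. By Propositions~\ref{generate} and~\ref{pbw}, $\Sh(G_C)$ is the direct sum of the subcategories generated by these images. By Proposition~\ref{monad}(3), the summand of $\bc$ is $\cK\lmod$, and $I_\bc$ is the free module functor. By Proposition~\ref{formal}, $\cK\simeq\HH_\bc$ as algebras in the dg category of kernels. The statement for $\Sh_c$ follows by taking compact objects.
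\end{proof}

\begin{proof}[Proof of Corollary~\ref{characters}]
By Theorem~\ref{main},
$$\Hom^*(I\cL,I\cL')=\bigoplus_\gamma H^*(Z,\cL^{-1}\otimes\gamma_*\cL')\otimes\Sym_{\fz^*[-2]}.$$
The variety $Z$ is homotopy equivalent to a real torus, so a nontrivial rank one local system on it has no cohomology. The morphism $[H]$ acts on $\cL$ by the Gysin image of the identity of $\cL|_H$. This proves (1). For $C=\Gm$, the divisor $H$ in the torus $Z$ is principal, which gives (2). Part (3) follows from Lemma~\ref{formalext}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{notsmash}]
Let $A_0$ be the smash product in the statement, and suppose that $\varphi:A_0\to A$ is a graded isomorphism. In both algebras, the elements of degree at most one generate $B=\CC[W]\#H^*(T_E)$, where $H^*(T_E)=\Lambda(\ft^*\otimes H^1(E))$.

\emph{Step 1: we may assume that $\varphi$ is the identity on $B$.} It suffices to extend every graded automorphism of $B$ to $A_0$. These automorphisms correspond to those of the quadratic dual $\CC[W]\#\CC[U]$, where $U\simeq\ft\otimes\CC^2$. The group $W$ acts freely on $U$ outside codimension two, so this algebra is $\End_{\CC[U]^W}(\CC[U])$. For the same reason, a graded automorphism of its centre $\CC[U]^W$ lifts to an element of the normalizer of $W$ in $GL(U)$, which is $W\cdot GL_2$.

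An automorphism trivial on the centre is determined, up to inner ones, by a divisor class on $U/W$. The class group is $\Hom(W,\CC^\times)$, and its nontrivial element is realized by $w\mapsto\operatorname{sgn}(w)w$. A graded inner automorphism is conjugation by a unit of $\CC[W]$. So the automorphism group is generated by $GL_2$, the sign twist and these conjugations. All of them extend to $A_0$.

\emph{Step 2: Drinfeld's generators} \cite{Dr}. In $A$, put
$$\Delta_\alpha=[\ker\alpha]s_\alpha,\qquad D(u)=\sum_{\alpha>0}\langle u,\alpha^\vee\rangle\Delta_\alpha,\qquad\tilde u=u-D(u).$$
By \eqref{principal}, the map $u\mapsto\tilde u$ is $W$-equivariant. The class $[\ker\alpha]$ spans the top exterior power of $(1-s_\alpha)H^1(T_E)$. So $\Delta_\alpha$ and $\tilde u$ commute with $H^*(T_E)$, and $[\tilde u,\Delta_\alpha]=\langle u,\alpha^\vee\rangle\tilde\alpha\Delta_\alpha$. Expanding $[u,v]=0$ gives $[\tilde u,\tilde v]=-[D(u),D(v)]$.

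For distinct positive roots of $SL_3$, the product $\omega=[\ker\alpha][\ker\beta]$ is nonzero and independent of the pair. Let $s_3=s_1s_2s_1$. For the fundamental weights we get
\begin{equation}\label{commutator}
[\tilde\varpi_1,\tilde\varpi_2]=-\omega\big([s_1,s_2]+[s_1,s_3]+[s_3,s_2]\big)=\omega(s_1s_2-s_2s_1)\ne0 .
\end{equation}

\emph{Step 3.} Write $\varphi(u)=\sum_w(\tilde v_w+\beta_w)w$, with $v_w\in\ft^*$ and $\beta_w\in H^2(T_E)$. It commutes with $H^1(T_E)$, so $\tilde v_w+\beta_w$ annihilates $(1-w)H^1(T_E)$. Hence $v_w=0$ for $w\neq1$, $\beta_w=0$ for a $3$-cycle, and $\beta_{s_\alpha}\in\CC[\ker\alpha]$. Since $\varphi$ is $W$-equivariant and surjective,
$$\varphi(u)=a\tilde u+\beta(u)+\sum_{\alpha>0}\lambda_\alpha(u)\Delta_\alpha,$$
with $a\in\CC^\times$, $\beta(u)\in H^2(T_E)$, and $\lambda_\alpha$ an $s_\alpha$-invariant linear form. The part of $[\varphi(u),\varphi(v)]=0$ which is linear in the Drinfeld generators is
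$$a\sum_{\alpha>0}\big(\lambda_\alpha(v)\langle u,\alpha^\vee\rangle-\lambda_\alpha(u)\langle v,\alpha^\vee\rangle\big)\tilde\alpha\Delta_\alpha .$$
Taking $u=\alpha$ gives $\lambda_\alpha=0$. Then $0=[\varphi(u),\varphi(v)]=a^2[\tilde u,\tilde v]$, which contradicts \eqref{commutator}.

For the last assertion, the simple objects of both categories are indexed by the irreducible representations $\rho$ of $W$. The Ext algebras of $\bigoplus\rho^{\oplus\dim\rho}$ are opposite to $A$ and $A_0$. The two-dimensional $\rho$ is the only one with $\operatorname{Ext}^1(\rho,\rho)\neq0$. So an equivalence preserving simple objects would match these sums, and give $A\simeq A_0$.
\end{proof}

\appendix
\section{Formality of the Hecke algebra}

We use Deligne's principle that purity implies formality. In the form given in \cite{CH}, it is also the tool used in \cite{Li1}. Here we apply it to kernels.

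Fix an isomorphism $\Ql\simeq\CC$. The kernels $\delta_\gamma$, $\cP$ and $\cK$ come from $\ell$-adic complexes. The passage from $\ell$-adic to Betti complexes is fully faithful and commutes with the sheaf operations \cite[\S6.1]{BBD}, and so does the Riemann--Hilbert correspondence. So it is enough to identify the algebra $\cK$ in the $\ell$-adic or in the Betti setting.

Let first $C=\Ga$ or $E$. Choose a finitely generated field $k\subset\CC$ over which $C$, the layers and the components of the fixed loci $Z^\gamma$ are defined. The local system underlying $\cC$ has finite monodromy, so we may assume that $\cC$ and the isomorphisms $\gamma_*\cC\simeq\cC$ are defined over $k$ as well. Let $\sigma\in\operatorname{Aut}(\CC/k)$ extend a geometric Frobenius element at a closed point of a smooth model of $k$. We take the point to have residue characteristic different from $\ell$, and $C$ to have good reduction there. We measure weights by the eigenvalues of $\sigma$.

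The automorphism $\sigma$ acts on the monoidal dg category of $\ell$-adic kernels on $Z\times Z$. In the category of its fixed objects, Hom complexes are the fibres of $\sigma-1$. Let $\Pure$ be the full subcategory of fixed objects formed by direct sums of the $\delta_\gamma[-2n](-n)$, $n\ge0$. It is closed under convolution.

\begin{lem}\label{discrete}
The mapping spaces of $\Pure$ are discrete, and $\Pure$ maps faithfully to the homotopy category of kernels.
\end{lem}

\begin{proof}
The components $Y$ in \eqref{homs} are affine spaces, or torsors under powers of $E$. So the space $\Hom^j(\delta_\gamma[-2m](-m),\delta_\eta[-2n](-n))$ is pure of weight $j$, and $\sigma-1$ is invertible on it for $j\ne0$. The fibre of $\sigma-1$ therefore has no negative cohomology, and its $H^0$ is $(\Hom^0)^\sigma$. The same holds for direct sums, because the $\delta_\gamma$ are compact.
\end{proof}

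So $\Pure$ is an ordinary monoidal category. The kernel $\HH_\bc$ lies in it, once we replace $\fz^*[-2]$ by $\fz^*[-2](-1)$. The multiplication given by \eqref{relations} is a morphism of $\Pure$, because cycle classes are fixed by $\sigma$.

For $C=\Gm$ we compare with $E=\CC^\times/\tau^{\mathbb Z}$, where $0<\tau<1$. A layer $Z\subset T$ meets $T_c$, and $T_c$ injects into $T_E$. So the image $Z_E$ of $Z$ is a layer with the same $M$ and $\Gamma$. A thin $\Gamma$-stable tube $Z^\epsilon$ around $Z\cap T_c$ is open in both $Z$ and $Z_E$. Each $Z^\gamma$ retracts onto $Z^\gamma\cap Z^\epsilon$. By \eqref{homs}, restriction from $Z\times Z$ to $Z^\epsilon\times Z^\epsilon$ is thus a fully faithful monoidal functor on the category generated by the $\delta_\gamma$.

\begin{defn}\label{formallift}
For $C=\Ga$ or $E$, the \emph{formal lift} of $\HH_\bc$ is the image in $\Sh(Z\times Z)$ of the algebra $\HH_\bc$ in $\Pure$. For $C=\Gm$, it is the unique lift whose restriction to $Z^\epsilon\times Z^\epsilon$ is that of the formal lift for $(Z_E,\cC)$.
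\end{defn}

\begin{prop}\label{formal}
The algebra $\cK$ in $\Sh(Z\times Z)$ is isomorphic to the formal lift of $\HH_\bc$. In particular the formal lift does not depend on the choices made.
\end{prop}

\begin{proof}
Let $C=\Ga$ or $E$. The kernel $\cP$ is defined over $k$, so its internal endomorphism algebra $\cK$ is an algebra in the category of $\sigma$-fixed objects. The morphisms $T_\gamma$ and the Chern classes $u:\delta_1[-2](-1)\to\cK$ are fixed by $\sigma$. So are the elements $b(u)$, which are built from them. Hence the isomorphism $\HH_\bc\to\cK$ of Proposition~\ref{relation} lifts to the category of fixed objects, and $\cK$ is an algebra in $\Pure$. By Lemma~\ref{discrete}, an algebra in $\Pure$ is determined by its multiplication in the homotopy category. This multiplication is \eqref{relations}.

Let $C=\Gm$. For $Q=G,P,L$, send $g\in Q$ to the bundle on $\CC^\times/\tau^{\mathbb Z}$ with multiplier $g$. For a suitable choice of $d\zeta$, this map $Q/Q\to Q_E$ identifies the charts of Proposition~\ref{chart} at every point of $T_c$. Since $T_c/W_Q$ is compact and injects into $T_E/W_Q$, it is an isomorphism over a neighbourhood of $T_c/W_Q$. So the algebras $\cK$ attached to $Z$ and $Z_E$ agree on $Z^\epsilon\times Z^\epsilon$, and the claim follows from the elliptic case.
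\end{proof}

\begin{lem}\label{formalext}
Let $C=E$, and let $\cL$ have finite order. Then the dg algebra $\End(I_\bc\cL)$ is formal.
\end{lem}

\begin{proof}
Enlarge $k$ so that $\cL$, and the isomorphisms $\gamma_*\cL\simeq\cL$ for $\gamma\in\Gamma_\cL$, are defined over it. Then $\sigma$ acts on this dg algebra. By Corollary~\ref{characters}(1), its $j$-th cohomology is pure of weight $j$. As in Lemma~\ref{discrete}, complexes with an automorphism which have this property form an ordinary monoidal category, on which $H^*$ is fully faithful. So the algebra is isomorphic to its cohomology.
\end{proof}

\begin{thebibliography}{BZN2}

\bibitem[BBD]{BBD} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BZN1]{BZN1} D.~Ben-Zvi, D.~Nadler, \emph{Elliptic Springer theory}, Compos. Math. 151 (2015).

\bibitem[BZN2]{BZN2} D.~Ben-Zvi, D.~Nadler, \emph{Betti geometric Langlands}, Proc. Sympos. Pure Math. 97.2 (2018).

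\bibitem[CH]{CH} J.~Cirici, G.~Horel, \emph{Mixed Hodge structures and formality of symmetric monoidal functors}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).

\bibitem[Dr]{Dr} V.~Drinfeld, \emph{Degenerate affine Hecke algebras and Yangians}, Funct. Anal. Appl. 20 (1986).

\bibitem[DG]{DG} V.~Drinfeld, D.~Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

\bibitem[FGL]{FGL} D.~Fr\u{a}\c{t}il\u{a}, S.~Gunningham, P.~Li, \emph{The Jordan--Chevalley decomposition for $G$-bundles on elliptic curves}, Represent. Theory 26 (2022).

\bibitem[G1]{G1} S.~Gunningham, \emph{Generalized Springer theory for $D$-modules on a reductive Lie algebra}, Selecta Math. 24 (2018).

\bibitem[G2]{G2} S.~Gunningham, \emph{A derived decomposition for equivariant $D$-modules}, arXiv preprint (2017).

\bibitem[HM]{HM} C.~Heyer, L.~Mann, \emph{6-functor formalisms and smooth representations}, arXiv preprint (2024).

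\bibitem[Li1]{Li1} P.~Li, \emph{Derived categories of character sheaves}, arXiv preprint (2018).

\bibitem[Li2]{Li2} P.~Li, \emph{Derived categories of character sheaves II: canonical induction/restriction functors}, arXiv preprint (2023).

\bibitem[LN]{LN} P.~Li, D.~Nadler, \emph{Uniformization of semistable bundles on elliptic curves}, Adv. Math. 380 (2021).

\bibitem[LNY]{LNY} P.~Li, D.~Nadler, Z.~Yun, \emph{Functions on the commuting stack via Langlands duality}, Ann. of Math. 200 (2024).

\bibitem[Lur]{Lur} J.~Lurie, \emph{Higher Algebra} (2017).

\bibitem[L1]{L1} G.~Lusztig, \emph{Intersection cohomology complexes on a reductive group}, Invent. Math. 75 (1984).

\bibitem[L2]{L2} G.~Lusztig, \emph{Cuspidal local systems and graded Hecke algebras I}, Publ. Math. IH\'ES 67 (1988).

\bibitem[L3]{L3} G.~Lusztig, \emph{Cuspidal local systems and graded Hecke algebras II}, CMS Conf. Proc. 16 (1995).

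\bibitem[MM]{MM} R.~Maksimau, A.~Minets, \emph{KLR and Schur algebras for curves and semi-cuspidal representations}, Int. Math. Res. Not. (2023).

\bibitem[RR1]{RR1} L.~Rider, A.~Russell, \emph{Perverse sheaves on the nilpotent cone and Lusztig's generalized Springer correspondence}, Proc. Sympos. Pure Math. 92 (2016).

\bibitem[RR2]{RR2} L.~Rider, A.~Russell, \emph{Formality and Lusztig's generalized Springer correspondence}, Algebr. Represent. Theory 24 (2021).

\bibitem[So]{So} M.~Solleveld, \emph{Graded Hecke algebras and equivariant constructible sheaves on the nilpotent cone}, arXiv preprint (2022).

\end{thebibliography}

\end{document}
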